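\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\ex}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Random flips on one-face cubic maps\\ and Aldous' conjecture on the triangulation walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the random walk that flips a uniformly chosen inner edge of a cubic map with one face and $n$ leaves.
In the planar case this is the flip walk on the triangulations of a convex $n$-gon.
Aldous conjectured that its relaxation time has order $n^{3/2}$, which is the order of the lower bound of Molloy, Reed and Steiger.
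We disprove this conjecture by a power of $n$: the relaxation time and the mixing time are at least $c\,n^{1.759}$.
The same bound holds in every fixed genus.
We also disprove the companion conjecture for the branch-rotation walk on cladograms, where we obtain the lower bound $c\,n^{39/23}$.

The proof constructs a slowly varying function by inserting one leaf at a time and correcting the function at the place of insertion.
The effect of the correction is computed exactly from the square and pentagon relations between flips.
\end{abstract}

\section{Introduction}\label{sec:intro}

Cubic maps and their duals, the triangulations, have been counted since the work of Tutte \cite{T62}, and much is now known about the shape of a large uniform one.
Drmota, Noy, Requil\'e and Ru\'e \cite{DNRR22} found the limit laws for the root face and for the largest components of a random cubic planar map.
Albenque, Fusy and Leh\'ericy \cite{AFL22} determined the scaling limit of random 3-connected cubic planar maps.

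Far less is known about the dynamics of these objects.
Their natural local move is the \textit{flip}: contract an edge, and expand the resulting vertex of degree four in the other direction.
Random flips have been used to sample cubic maps and triangulations since the 1980s \cite{KKM85}, and the basic question is how many flips are needed to reach equilibrium.
Bounds have been given by Budzinski \cite{B17} for triangulations of the sphere and by Caraceni and Stauffer \cite{CS20} for quadrangulations.

\medskip

This paper deals with cubic maps that have leaves and a single face.
The planar ones are the cubic plane trees, dual to the triangulations of a convex $n$-gon, and the flip walk on them is the most studied instance of the problem.
It is known as the \textit{triangulation walk}, and it is the simple random walk on the graph of the associahedron.
Molloy, Reed and Steiger \cite{MRS99} proved in the 1990s that it mixes in polynomial time and that it needs $\Omega(n^{3/2})$ steps.
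The upper bound was reduced to $O(n^5\log n)$ by McShine and Tetali \cite{MT99}, to $O(n^3\log^3 n)$ by Eppstein and Frishberg \cite{EF23}, and recently to $n^2(\log n)^{O(1)}$ by Alev, Frishberg, Sarantis and Tetali \cite{AFST26}.
To our knowledge the lower bound has never been improved, and it was expected to be sharp.
Aldous \cite{A03} conjectured that the relaxation time has order $n^{3/2}$, both for the triangulation walk and for its non-plane version, the branch-rotation walk on cladograms.

We show that both conjectures are false, and that the exponent $3/2$ itself is wrong.

\medskip

The conjecture has a simple motivation.
The large-scale shape of a tree changes when two of its main branch points are adjacent and the edge between them is flipped, which happens on average once every $n^{3/2}$ steps.
Moreover, no cut of the state space is much narrower than this: the edge expansion of the associahedron is $n^{-1/2}$ up to a logarithmic factor \cite{EF23}.
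Informally, what this count overlooks is that such a flip is likely to be undone, and that the same happens at every smaller scale.
A proof has to use a test function that feels all the scales.

We obtain such a function by induction on the number of leaves.
A uniform map with $n+1$ leaves arises from a uniform map with $n$ leaves by attaching a leaf to a uniform side of an edge.
This is the growth rule of R\'emy \cite{R85}; with a loop at the new leaf, it is the attachment of a cherry in \cite{DNRR22}.
If a function is extended by ignoring the new leaf, then its energy drops by a factor of about $1-1/(2n)$, because the new leaf blocks one flip.
This gives the exponent $3/2$.
Our idea is to subtract, in addition, a multiple of the increment of the function along the blocked flip.
The energy then drops by a factor of about $1-0.759/n$, provided that the function is nearly harmonic, and the gains accumulate to a power of $n$.

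Several ingredients have classical counterparts.
Removal and insertion of leaves underlie the \textit{upper} bounds of Aldous \cite{A00} and Schweinsberg \cite{S02} for a different chain on cladograms, and those of \cite{CS20}.
Lemma~\ref{lem:bochner} is a discrete Bochner identity in the spirit of \cite{BCDP06}.
Correctors and resolvents are standard tools in the homogenisation of reversible chains \cite{KV86}.

\subsection{Results on cubic maps}

The \textit{relaxation time} of a reversible chain is $1/(1-\beta)$, where $\beta$ is the second largest eigenvalue of its transition matrix.
Throughout the paper we put
\begin{equation*}
	\theta = \frac{3\sqrt5-1}{22}\approx 0.25946.
\end{equation*}
One step of the triangulation walk chooses one of the $n-3$ diagonals uniformly at random and flips it.

\begin{theorem}\label{thm:polygon}
	There is a constant $c>0$ such that, for all $n\ge4$, the relaxation time $\tau_n$ of the triangulation walk on a convex $n$-gon satisfies
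	\begin{equation*}
		\tau_n \ge c\, n^{3/2+\theta}, \qquad\text{where } \frac32+\theta=\frac{32+3\sqrt5}{22}\approx 1.75946.
	\end{equation*}
\end{theorem}

\paragraph{Remark.}
The total variation mixing time of a reversible chain with relaxation time $\tau$ is at least $(\tau-1)\log 2$; see \cite[Theorem 12.5]{LP17}.
Hence all our bounds hold for mixing times as well, and for the lazy versions of the walks.
Together with \cite{AFST26}, Theorem \ref{thm:polygon} confines the exponent of the triangulation walk to the interval $[1.759,\,2]$.

\medskip

The phenomenon does not depend on planarity.
Consider the maps of genus $g$ with one face, with $n$ leaves of which one is the root, and with all other vertices of degree three.
The \textit{flip walk} on these maps flips at each step a uniform edge among those not incident with a leaf.
Theorem \ref{thm:polygon} is the case $g=0$ of the next result.

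\begin{theorem}\label{thm:genus}
	For every $g\ge0$ there is a constant $c_g>0$ such that, for all $n\ge4$, the flip walk on rooted one-face cubic maps of genus $g$ with $n$ leaves has relaxation time at least $c_g\,n^{3/2+\theta}$.
\end{theorem}

\subsection{Results on cladograms}

A \textit{cladogram} is a tree, with no embedding, that has $n$ labelled leaves and all other vertices of degree three.
After contracting one of its $n-3$ inner edges, there are two other ways to expand the new vertex.
These moves are called \textit{branch rotations}, or nearest neighbour interchanges in phylogenetics.
The \textit{branch-rotation walk} performs one of the $2(n-3)$ moves uniformly at random.

\begin{theorem}\label{thm:clad}
	There is a constant $c>0$ such that, for all $n\ge4$, the branch-rotation walk on cladograms with $n$ leaves has relaxation time at least $c\,n^{39/23}$, where $39/23\approx1.69565$.
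\end{theorem}

\paragraph{Outline of the paper.}

Section \ref{sec:prelim} describes how flips interact with the insertion of a leaf.
Section \ref{sec:lift} contains the main computation, namely the energy of the corrected extension.
Theorems \ref{thm:polygon} and \ref{thm:genus} are proved in Section \ref{sec:maps}, and Theorem \ref{thm:clad} in Section \ref{sec:clad}.
The proofs use none of the earlier bounds quoted above.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic definitions.}

A \textit{map} of genus $g$ is a connected graph cellularly embedded in the closed oriented surface of genus $g$, up to orientation-preserving homeomorphism.
Let $\U_n$ be the set of maps of genus $g$ with one face, $n$ leaves labelled $1,\dots,n$, and all other vertices of degree three.
The genus is fixed and is omitted from the notation.
We always assume that $n\ge k$, where
\begin{equation*}
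	k=4 \quad\text{if } g=0, \qquad\qquad k=2\quad\text{if } g\ge1.
\end{equation*}
These maps have no non-trivial automorphisms.
They have no loops either, since a loop at a cubic vertex bounds a face of degree one.

An edge is \textit{pendant} if it is incident with a leaf, and \textit{inner} otherwise.
By Euler's formula, a map in $\U_n$ has $n-3+6g$ inner edges and $2n-3+6g$ edges in total.
Every edge has two \textit{sides}, so the number of sides of edges is
\begin{equation*}
	M_n = 4n-6+12g\ \ge 10.
\end{equation*}
We write $|\eps|$ for the edge that carries the side $\eps$.

\subsection{Flips and insertion of leaves}\label{ssec:flips}

\paragraph{Flips.}

Let $d$ be an inner edge of $T\in\U_n$.
Contracting $d$ creates a vertex with four half-edges in cyclic order, and they can be split into two consecutive pairs in two ways.
One way gives back $T$, and the other gives the map $T^d\in\U_n$.
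We call the new edge $d$ again.
All other edges, and their sides, keep their names.
The operation $(T,d)\mapsto(T^d,d)$ is an involution.

Two distinct inner edges are called \textit{disjoint}, \textit{adjacent} or \textit{parallel} when they have respectively zero, one or two common endpoints.
Flipping one of the two edges does not change the type of the pair.

\begin{lemma}\label{lem:parallel}
	If $d$ and $e$ are parallel in $T$, then $T^d=T^e=T$.
\end{lemma}

\begin{proof}
	Let $a$ and $b$ be the remaining half-edges at the two endpoints.
	If they were on the same side of the cycle formed by $d$ and $e$, this cycle would bound a face of degree two.
	This is impossible, because the only face is incident with the leaves.
	So the contraction of $d$ gives a vertex with cyclic order $(a,e,b,e)$.
	Its two expansions have rotations $(a,e,d),(b,e,d)$ and $(a,d,e),(b,d,e)$, and they differ only by the names of $d$ and $e$.
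\end{proof}

\paragraph{Insertion.}

Given $T\in\U_n$ and a side $\eps$ of one of its edges, let $T+\eps$ be the map obtained by subdividing $|\eps|$ and attaching a leaf with label $n+1$ to the new vertex, on the side $\eps$.
We write $\eps\sim\eps'$ if the two sides meet at a corner of a cubic vertex of $T$.

\begin{lemma}\label{lem:insertion}
	The operation $(T,\eps)\mapsto T+\eps$ is a bijection onto $\U_{n+1}$.
	The flips of $T+\eps$ lead to the following maps, listed with multiplicity:
	\begin{itemize}
		\item[\rm(a)] $T^e+\eps$, for every inner edge $e\ne|\eps|$ of $T$;
		\item[\rm(b)] $T+\eps'$, for every side $\eps'\sim\eps$.
	\end{itemize}
\end{lemma}

\begin{proof}
	The inverse operation deletes the leaf $n+1$ and smooths the resulting vertex of degree two.
	The inner edges of $T+\eps$ are the inner edges $e\neq|\eps|$ of $T$, together with those halves of $|\eps|$ that end at a cubic vertex of $T$.
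	Flipping $e$ commutes with the insertion, which gives (a).

	Now consider a half of $|\eps|$ ending at a cubic vertex $p$.
	The four half-edges around it are, in cyclic order, the other half of $|\eps|$, the new pendant edge, the edge $a$ that meets $\eps$ at a corner of $p$, and the third edge at $p$.
	The flip pairs the new pendant edge with $a$.
	In other words, it moves the new leaf across that corner, which gives (b).
\end{proof}

Let $T|_k\in\U_k$ be the map obtained from $T\in\U_n$ by deleting the leaves $n,n-1,\dots,k+1$.
By Lemma~\ref{lem:insertion}, if $T$ is uniform then so is $T|_k$.

\subsection{Energy and spectral gap}

The symbol $\ex$ denotes expectation for the uniform measure on the set where the function is defined.
For $f\colon\U_n\to\mathbb{R}$ we put
\begin{equation*}
	u_d(T)=f(T^d)-f(T) \quad\text{if $d$ is inner}, \qquad\qquad u_d(T)=0\quad\text{if $d$ is pendant}.
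\end{equation*}
The \textit{Laplacian} and the \textit{energy} of $f$ are
\begin{equation*}
	Lf=\sum_d u_d
	\qquad\text{and}\qquad
	\En(f)=\ex\sum_d u_d^2=-2\,\ex[f\,Lf].
\end{equation*}
The operator $L$ is symmetric, since flips are involutions.

Let $\omega(T)$ be the cyclic order in which the labels appear along the face of $T$.
It is invariant under flips.
Rooting at the leaf $1$ identifies the maps with a given $\omega$ with the rooted maps of Theorem \ref{thm:genus}, and on them the flip walk has transition matrix $I+L/(n-3+6g)$.
Its relaxation time is therefore $(n-3+6g)/\lambda_n$, where $\lambda_n$ is the second smallest eigenvalue of $-L$ on rooted maps.
Applying the variational characterisation of $\lambda_n$ for each value of $\omega$, we get
\begin{equation}\label{eq:poincare}
	\En(f)\ \ge\ 2\lambda_n V(f), \qquad\text{where } V(f)=\ex\,\Var(f\mid\omega).
\end{equation}
Note that $\sqrt{V}$ is a seminorm and that $V(f)\le\ex f^2$.
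Our goal is to prove that $\lambda_n=O(n^{-1/2-\theta})$.

\paragraph{An illustrative example.}

Extend $f$ to $\U_{n+1}$ by $F(T+\eps)=f(T)$.
The flips of type (b) do not change $F$, and the flip of an inner edge $e$ of $T$ is available for $M_n-2$ of the $M_n$ sides.
Thus $\En(F)=(1-2/M_n)\En(f)$.
In particular, if $\chi$ is a function on $\U_k$ and $\chi_n(T)=\chi(T|_k)$, then
\begin{equation}\label{eq:baseline}
	\En(\chi_n)=\En(\chi)\prod_{j=k}^{n-1}\left(1-\frac{2}{M_j}\right)=O(n^{-1/2}).
\end{equation}
We shall see in Lemma \ref{lem:observable} that $\chi$ can be chosen with $V(\chi_n)$ bounded away from zero.
Then \eqref{eq:poincare} gives $\lambda_n=O(n^{-1/2})$, which recovers the bound of \cite{MRS99}.

\section{The energy of the corrected extension}\label{sec:lift}

In this section $f$ is an arbitrary function on $\U_n$, and we write $M=M_n$.
All sums over pairs are over \textit{ordered} pairs of distinct inner edges of $T$, unless stated otherwise.
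We need three quadratic quantities:
\begin{equation*}
	A=\ex\!\!\sum_{(d,e)\text{ adjacent}}\!\! u_du_e,
	\qquad
	B=\ex\!\!\sum_{(d,e)\text{ adjacent}}\!\! u_d^2,
	\qquad
	Q=\ex\sum_{(d,e)}\big(u_e(T^d)-u_e(T)\big)^2.
\end{equation*}
Although $Q$ involves order $n^2$ pairs, it is controlled by the energy and the Laplacian.

\begin{lemma}\label{lem:bochner}
	We have
	\begin{equation*}
		Q=4\,\ex(Lf)^2-4\,\En(f)+B-2A,
	\end{equation*}
	and moreover $B\le4\,\En(f)$ and $-A\le\cos(2\pi/5)\,B$.
\end{lemma}

\begin{proof}
	By Lemma \ref{lem:parallel}, if $d$ and $e$ are parallel then $u_d(T)=u_e(T)=u_e(T^d)=0$.
	Such pairs contribute to none of our sums.

	The operation $\rho(T,d,e)=(T^d,e,d)$ permutes the triples with $d,e$ disjoint, and also those with $d,e$ adjacent.
	In the first case the two flips commute, so $\rho^4$ is the identity.
	In the second case $d$ and $e$ span a tree with three vertices and five outgoing half-edges.
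	Alternate flips run cyclically through the five such trees, which are dual to the five triangulations of a pentagon, so $\rho^5$ is the identity.
	In a sum over triples we may therefore replace each term by its average over four, respectively five, iterates of $\rho$.

	Write $(T_i,d_i,e_i)=\rho^i(T,d,e)$ and $x_i=f(T_{i+1})-f(T_i)$, with indices modulo four or five.
	Then $\sum_ix_i=0$.
	Since $d_{i+1}=e_i$ and $e_i=d_{i-1}$, we have
	\begin{equation*}
		u_{d_i}(T_i)=x_i,\qquad u_{e_i}(T_i)=-x_{i-1},\qquad u_{e_i}(T_i^{d_i})=x_{i+1}.
	\end{equation*}
	So the terms $u_d^2$, $u_du_e$ and $(u_e(T^d)-u_e(T))^2$ become $x_i^2$, $-x_{i-1}x_i$ and $(x_{i-1}+x_{i+1})^2$.

	For disjoint edges we have $x_1+x_3=-(x_0+x_2)$, whence
	\begin{equation*}
		\sum_i(x_{i-1}+x_{i+1})^2=4(x_0+x_2)^2=-4\sum_ix_{i-1}x_i.
	\end{equation*}
	The disjoint pairs thus contribute to $Q$ the amount
	\begin{equation*}
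		4\,\ex\!\!\sum_{(d,e)\text{ disjoint}}\!\!u_du_e=4\big(\ex(Lf)^2-\En(f)-A\big).
	\end{equation*}

	For adjacent edges put $P_j=\sum_ix_ix_{i+j}$.
	Then $P_0+2P_1+2P_2=(\sum_ix_i)^2=0$, whence
	\begin{equation*}
		\sum_i(x_{i-1}+x_{i+1})^2=2P_0+2P_2=P_0-2P_1.
	\end{equation*}
	The adjacent pairs thus contribute $B+2A$.
	Adding the two contributions gives the identity.

	The bound on $B$ holds because an inner edge is adjacent to at most four others.
	Finally, the quadratic form $P_1$ on $\mathbb{R}^5$ has eigenvalues $\cos(2\pi j/5)$ for $0\le j\le4$, and the eigenvalue $1$ belongs to the constant vectors.
	As $\sum_ix_i=0$, we get $P_1\le\cos(2\pi/5)P_0$, which yields the bound on $-A$.
\end{proof}

The next statement is the core of the paper.

\begin{proposition}\label{prop:lift}
	Define $F\colon\U_{n+1}\to\mathbb{R}$ by
	\begin{equation}\label{eq:F}
		F(T+\eps)=f(T)-\theta\,u_{|\eps|}(T).
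	\end{equation}
	Then
	\begin{equation*}
		\En(F)\le\left(1-\frac{2+4\theta}{M}\right)\En(f)+\frac{3}{M}\,\ex(Lf)^2.
	\end{equation*}
\end{proposition}

\begin{proof}
	We first compute with an arbitrary real number $t$ in place of $\theta$.
	By Lemma \ref{lem:insertion},
	\begin{equation}\label{eq:two-types}
		M\,\En(F)=\ex\sum_{\eps}\ \sum_{\substack{e\text{ inner}\\ e\ne|\eps|}}\Big(u_e(T)-t\big(u_{|\eps|}(T^e)-u_{|\eps|}(T)\big)\Big)^2
		+t^2\,\ex\sum_{\eps}\sum_{\eps'\sim\eps}\big(u_{|\eps'|}-u_{|\eps|}\big)^2.
	\end{equation}

	We expand the first sum, recalling that each edge has two sides and that $u$ vanishes on pendant edges.
	The terms without $t$ give $(M-2)\En(f)$, and the terms in $t^2$ give $2t^2Q$.
	The terms linear in $t$ give
	\begin{equation*}
		-4t\,\ex\sum_{(d,e)}u_e(T)\big(u_d(T^e)-u_d(T)\big).
	\end{equation*}
	The involution $(T,d,e)\mapsto(T^e,d,e)$ changes the sign of $u_e$, so the expectation of $\sum u_e(T)u_d(T^e)$ is minus that of $\sum u_e(T)u_d(T)$.
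	The linear terms are therefore equal to
	\begin{equation*}
		8t\,\ex\sum_{(d,e)}u_du_e=8t\big(\ex(Lf)^2-\En(f)\big).
	\end{equation*}

	In the second sum of \eqref{eq:two-types}, each corner of a cubic vertex is crossed once in each direction.
	A vertex with incident edges $a,b,c$ contributes
	\begin{equation*}
		4(u_a^2+u_b^2+u_c^2)-4(u_au_b+u_bu_c+u_cu_a).
	\end{equation*}
	Every inner edge has two cubic endpoints, and parallel pairs contribute nothing.
	So the second sum equals $t^2(8\,\En(f)-2A)$.

	Collecting the terms and substituting the value of $Q$ from Lemma \ref{lem:bochner}, we obtain the identity
	\begin{equation}\label{eq:identity}
		M\,\En(F)=(M-2-8t)\,\En(f)+8t(1+t)\,\ex(Lf)^2+t^2(2B-6A).
	\end{equation}
	Since $\cos(2\pi/5)=(\sqrt5-1)/4$, the two inequalities of Lemma \ref{lem:bochner} give
	\begin{equation*}
		2B-6A\le\big(8+24\cos(2\pi/5)\big)\En(f)=(2+6\sqrt5)\,\En(f)=\frac4\theta\,\En(f).
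	\end{equation*}
	Now take $t=\theta$.
	The coefficient of $\En(f)$ is then at most $M-2-4\theta$, and $8\theta(1+\theta)<3$.
\end{proof}

\begin{remark}
	Identity \eqref{eq:identity} is easy to test for $g=0$ and $n=4$.
	Let $f$ take the values $1$ and $-1$ on the two triangulations of a square.
	Then $M=10$, $\En(f)=\ex(Lf)^2=4$ and $A=B=0$, so the identity gives $\En(F)=16(1+t^2)/5$.
	Directly, around each five-cycle of flips $F$ takes the values $1,\,1+2t,\,1,\,-1,\,-1$ or their opposites, which gives the same energy.
\end{remark}

\section{Slow relaxation of cubic maps}\label{sec:maps}

Proposition \ref{prop:lift} is useful only if $\ex(Lf)^2$ is negligible compared with the main terms.
We must also prevent the iterated extensions from degenerating into functions of $\omega$.
Both requirements are met by minimising, for each $n$, a combination of the energy and of the distance to a fixed observable.

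\subsection{A large-scale observable}

\begin{lemma}\label{lem:observable}
	There are a function $\chi$ on $\U_k$ and a constant $v>0$, both depending only on $g$, such that $\chi_n(T)=\chi(T|_k)$ satisfies $V(\chi_n)\ge v$ for all $n\ge k$.
\end{lemma}

\begin{proof}
	Suppose first that $g=0$.
	We view $T$ as a triangulation of an $n$-gon with labelled sides.
	Deleting a leaf then means contracting a side of the polygon, which collapses the triangle on that side.
	The sides labelled $1,2,3,4$ divide the $n$ vertices into four arcs $I_1,I_2,I_3,I_4$, numbered clockwise starting after side $1$.
	In $T|_4$ each arc becomes one vertex of a quadrilateral.
	Let $\chi=1$ if its diagonal joins $I_1$ to $I_3$, and $\chi=-1$ otherwise.

	A triangle of $T$ with vertices in three different arcs survives in $T|_4$.
	Hence $T$ has at most one triangle with vertices in $I_1$, $I_2$ and $I_3$, and if it has one then $\chi_n=1$.
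	Given $\omega$, three vertices that divide the boundary into paths of lengths $a,b,c$ form a triangle with probability
	\begin{equation*}
		\frac{C_{a-1}C_{b-1}C_{c-1}}{C_{n-2}}\ \ge\ \gamma\, n^{-3}.
	\end{equation*}
	Here $C_j$ is the $j$-th Catalan number, which has order $4^j(j+1)^{-3/2}$, and $\gamma>0$ is an absolute constant.
	Summing over the triples of vertices, and arguing in the same way for $I_2,I_3,I_4$, we find
	\begin{equation*}
		\PP(\chi_n=1\mid\omega)\ge\gamma\,\frac{|I_1||I_2||I_3|}{n^3},
		\qquad
		\PP(\chi_n=-1\mid\omega)\ge\gamma\,\frac{|I_2||I_3||I_4|}{n^3}.
	\end{equation*}
	The sizes of the arcs form a uniform composition of $n$ into four positive parts.
	With probability bounded away from zero they are all at least $n/8$, and then $\Var(\chi_n\mid\omega)\ge4(\gamma/512)^2$.

	Suppose now that $g\ge1$.
	Let $\sigma$ be the involution of $\U_n$ that takes the mirror image and exchanges the labels $1$ and $2$.
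	It commutes with the deletion of the other leaves.
	Take a one-face cubic map of genus $g$ without leaves, subdivide one edge twice, and attach the leaves $1$ and $2$ to the new vertices on opposite sides of the edge.
	Call the result $T_0\in\U_2$.
	The two new vertices are joined by a unique edge.
	In clockwise order, the leaf either follows this edge immediately at both vertices or precedes it immediately at both.
	The involution $\sigma$ exchanges these two cases, so $\sigma T_0\ne T_0$.

	Let $\chi$ be $1$ at $T_0$, $-1$ at $\sigma T_0$, and $0$ elsewhere, so that $\chi_n\circ\sigma=-\chi_n$.
	The conditional law of $\chi_n$ given $\omega$ depends only on the number of steps from $1$ to $2$ in $\omega$, and $\sigma$ preserves this number.
	Therefore $\ex[\chi_n\mid\omega]=0$, and $V(\chi_n)=\ex\chi_n^2=2/|\U_2|$.
\end{proof}

\subsection{Proofs of the main results}

\paragraph{Proof of Theorems \ref{thm:polygon} and \ref{thm:genus}.}

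Let $\chi_n$ and $v$ be as in Lemma \ref{lem:observable}.
By \eqref{eq:baseline} we can fix $n_0\ge k$ with $\En(\chi_{n_0})\le v/6$.
Define
\begin{equation*}
	\mu_{n_0}=1,\qquad \mu_{n+1}=\left(1-\frac{2+4\theta}{M_n}\right)\mu_n\quad\text{for } n\ge n_0.
\end{equation*}
Since $M_n=4n+O(1)$, we have $\mu_n=O(n^{-1/2-\theta})$.
Since $3<2+4\theta<10/3$ and $M_n\ge10$, we also have
\begin{equation}\label{eq:mu}
	\mu_{n+1}\ge\frac23\,\mu_n
	\qquad\text{and}\qquad
	\frac{3\mu_n}{M_n}\le\mu_n-\mu_{n+1}.
\end{equation}
For $n\ge n_0$ let
\begin{equation*}
	\Phi_n=\min_{f\colon\U_n\to\mathbb{R}}\left\{\frac{\En(f)}{2\mu_n}+\ex(f-\chi_n)^2\right\}.
\end{equation*}
The choice $f=\chi_{n_0}$ shows that $\Phi_{n_0}\le v/12$.
We claim that
\begin{equation}\label{eq:recursion}
	\Phi_{n+1}\le\left(1+\frac{3\mu_n}{M_n}\right)\Phi_n.
\end{equation}

Let $f$ be the minimiser for $\Phi_n$, and put $R=\ex(f-\chi_n)^2$ and $M=M_n$.
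As $\En(f)=-2\,\ex[fLf]$ and $L$ is symmetric, the first-order condition for the minimum is
\begin{equation}\label{eq:resolvent}
	Lf=\mu_n(f-\chi_n).
\end{equation}
In particular $\ex(Lf)^2=\mu_n^2R$.
Let $F$ be the extension \eqref{eq:F} of $f$.
Proposition \ref{prop:lift} and the first inequality in \eqref{eq:mu} give
\begin{equation}\label{eq:step-energy}
	\frac{\En(F)}{2\mu_{n+1}}
	\le\frac{\En(f)}{2\mu_n}+\frac{3\mu_n^2R}{2M\mu_{n+1}}
	\le\frac{\En(f)}{2\mu_n}+\frac{3\mu_n}{M}\,R.
\end{equation}
Next, we have $\chi_{n+1}(T+\eps)=\chi_n(T)$ and $\sum_\eps u_{|\eps|}=2Lf$.
Expanding the square and averaging over $\eps$,
\begin{equation*}
	\ex(F-\chi_{n+1})^2=R-\frac{4\theta}{M}\,\ex\big[(f-\chi_n)Lf\big]+\frac{2\theta^2}{M}\,\En(f).
\end{equation*}
The middle expectation equals $\mu_nR\ge0$ by \eqref{eq:resolvent}, and $4\theta^2<3$.
Hence
\begin{equation}\label{eq:step-distance}
	\ex(F-\chi_{n+1})^2\le R+\frac{3\mu_n}{M}\cdot\frac{\En(f)}{2\mu_n}.
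\end{equation}
The sum of \eqref{eq:step-energy} and \eqref{eq:step-distance} proves \eqref{eq:recursion}.

By the second inequality in \eqref{eq:mu}, we have $\sum_{n\ge n_0}3\mu_n/M_n\le\mu_{n_0}=1$.
It follows from \eqref{eq:recursion} that
\begin{equation*}
	\Phi_n\le\exp(1)\,\Phi_{n_0}\le v/4\qquad\text{for all } n\ge n_0.
\end{equation*}
The minimiser $f$ for $\Phi_n$ therefore satisfies
\begin{equation*}
	\En(f)\le\frac{\mu_nv}{2}
	\qquad\text{and}\qquad
	\sqrt{V(f)}\ge\sqrt{V(\chi_n)}-\sqrt{\ex(f-\chi_n)^2}\ge\frac{\sqrt v}{2}.
\end{equation*}
Substituting in \eqref{eq:poincare}, we conclude that $\lambda_n\le\mu_n=O(n^{-1/2-\theta})$.
The relaxation time is $(n-3+6g)/\lambda_n$, so Theorem \ref{thm:genus} follows after adjusting the constant for the finitely many $n<n_0$.
Theorem \ref{thm:polygon} is the case $g=0$.
\qed

\section{Slow relaxation of cladograms}\label{sec:clad}

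We follow the same scheme, with the pentagon replaced by the Petersen graph.
The final step is shorter, because there is no invariant cyclic order.

We identify an edge of a cladogram with the bipartition of the leaves that it defines, so a rotation at $e$ preserves all the other edges.
Write $T'\sim_eT$ if $T'$ is one of the two cladograms obtained from $T$ by a rotation at the inner edge $e$.
For a function $f$ on cladograms with $n$ leaves, put
\begin{equation*}
	w_e(T)=\sum_{T'\sim_eT}\big(f(T')-f(T)\big),
	\qquad
	Lf=\sum_ew_e,
	\qquad
	\En(f)=\ex\sum_e\sum_{T'\sim_eT}\big(f(T')-f(T)\big)^2,
\end{equation*}
with $w_e=0$ for pendant edges.
Again $\En(f)=-2\,\ex[fLf]$.
The relaxation time is $2(n-3)/\lambda_n$, where now $\lambda_n$ is the minimum of $\En(f)/(2\,\Var f)$ over the non-constant functions on cladograms.

We shall use the following identity for three real numbers with mean $\bar y$:
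\begin{equation}\label{eq:three}
	\sum_{i\ne j}(y_i-y_j)^2=6\sum_i(y_i-\bar y)^2=6\sum_iy_i^2-2\Big(\sum_iy_i\Big)^2.
\end{equation}
On three cladograms related by rotations at an edge $e$ we have $w_e=-3(f-\bar f)$.
Hence
\begin{equation*}
	W:=\ex\sum_ew_e^2=\frac32\,\En(f).
\end{equation*}
With sums over ordered pairs of distinct inner edges, we define as before
\begin{equation*}
	A=\ex\!\!\sum_{(d,e)\text{ adjacent}}\!\!w_dw_e,
	\qquad
	Q=\ex\sum_{(d,e)}\ \sum_{T'\sim_eT}\big(w_d(T')-w_d(T)\big)^2.
\end{equation*}

\begin{lemma}\label{lem:petersen}
	We have $Q-2A\le6\,\ex(Lf)^2+\frac{22}{3}\,W$.
\end{lemma}

\begin{proof}
	Write $Q=Q_0+Q_1$, where the two terms come from disjoint and from adjacent pairs.

	Rotations at two disjoint edges $d,e$ generate a $3\times3$ array of cladograms.
	Let $h$ be the orthogonal projection of $f$ onto the functions on the array with zero row sums and zero column sums.
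	Summing over the array, $\sum w_dw_e=9\sum h^2$, while \eqref{eq:three} shows that the terms of $Q_0$ add up to $54\sum h^2$.
	Therefore
	\begin{equation}\label{eq:Q0}
		Q_0=6\big(\ex(Lf)^2-W-A\big).
	\end{equation}

	Two adjacent inner edges have five subtrees attached to them, and these can be reconnected in $15$ ways.
	Each of the two edges separates a pair of subtrees from the other three, and the two pairs are disjoint.
	So the $15$ cladograms are the edges $pq$ of the Petersen graph, and the triples $(T,d,e)$ are its $30$ arcs $(p,q)$.
	A rotation at $d=p$ keeps $q$ and replaces $p$ by another neighbour of $q$.

	Let $P$ be the adjacency matrix of the Petersen graph, whose eigenvalues are $3$, $1$ and $-2$.
	By orthogonal decomposition we can write
	\begin{equation*}
		f(pq)=\varphi(p)+\varphi(q)+\kappa(pq),
	\end{equation*}
	where $\kappa$ sums to zero over the three edges at each vertex.
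	The value of $w_d$ at the arc $(p,q)$ is then
	\begin{equation*}
		w(p,q)=\sum_{p'\sim q}f(p'q)-3f(pq)=(P\varphi)(q)-3\varphi(p)-3\kappa(pq).
	\end{equation*}
	Let $K$ be the sum of $\kappa^2$ over the arcs.
	In the following sums over arcs the products of $\kappa$ with $\varphi$ or $P\varphi$ cancel, and the third line uses \eqref{eq:three}:
	\begin{align*}
		X&:=\sum_{(p,q)}w(p,q)^2=3\,\langle\varphi,(9-P^2)\varphi\rangle+9K,\\
		Y&:=\sum_{(p,q)}w(p,q)\,w(q,p)=-\langle\varphi,P(9-P^2)\varphi\rangle+9K,\\
		Z&:=\sum_{(p,q)}\ \sum_{q'\sim p}\big(w(p,q')-w(p,q)\big)^2=2\,\langle\varphi,P^2(9-P^2)\varphi\rangle+54K.
	\end{align*}
	Consequently
	\begin{equation*}
		Z-8Y-\tfrac{10}{3}X=2\,\big\langle\varphi,(9-P^2)(P-1)(P+5)\varphi\big\rangle-48K\le0,
	\end{equation*}
	since the polynomial in $P$ vanishes at $3$ and $1$ and is negative at $-2$.
	We sum this inequality over all copies of the Petersen graph.
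	As an inner edge is adjacent to at most four others, we get $Q_1-8A\le\frac{40}{3}W$.
	Adding \eqref{eq:Q0} proves the lemma.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:clad}.}

Let $T+d$ be the cladogram obtained by attaching the leaf $n+1$ to the middle of the edge $d$ of $T$.
Every cladogram with $n+1$ leaves arises exactly once in this way, and each $T$ has $M=2n-3$ edges.
The rotations of $T+d$ lead to $T'+d$, where $T'\sim_eT$ and $e\ne d$, and to $T+e$, where $e\neq d$ is any edge sharing a cubic vertex with $d$.

For $t\ge0$ define
\begin{equation*}
	F(T+d)=f(T)-t\,w_d(T).
\end{equation*}
We expand $M\En(F)$ as in the proof of Proposition \ref{prop:lift}.
The rotations of the first kind give $(M-1)\En(f)+t^2Q$ together with the linear term
\begin{equation*}
	-2t\,\ex\sum_{(d,e)}\sum_{T'\sim_eT}\big(f(T')-f(T)\big)\big(w_d(T')-w_d(T)\big)
	=4t\,\ex\sum_{(d,e)}w_dw_e
	=4t\big(\ex(Lf)^2-W\big),
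\end{equation*}
where the first equality follows by exchanging $T$ and $T'$.
The rotations of the second kind give $t^2(8W-2A)$.
Using Lemma \ref{lem:petersen} and $W=\frac32\En(f)$, we arrive at
\begin{equation}\label{eq:clad-step}
	M\,\En(F)\le(M-1-6t+23t^2)\,\En(f)+(4t+6t^2)\,\ex(Lf)^2.
\end{equation}

Now choose $f$ with $Lf=-\lambda_nf$, $\ex f=0$ and $\ex f^2=1$.
Then $\En(f)=2\lambda_n$ and $\ex(Lf)^2=\lambda_n^2$.
Furthermore,
\begin{equation*}
	\ex F=\ex f-\frac tM\,\ex Lf=0
	\qquad\text{and}\qquad
	\ex F^2=1+\frac{2t\lambda_n+t^2W}{M}\ge1,
\end{equation*}
so that $\lambda_{n+1}\le\En(F)/2$.
Taking $t=0$ in \eqref{eq:clad-step} gives $\lambda_{n+1}\le(1-1/M)\lambda_n$, and hence $\lambda_n=O(n^{-1/2})$.
Taking $t=3/23$, for which $4t+6t^2<1$, gives
\begin{equation*}
	\lambda_{n+1}\le\left(1-\frac{32}{23(2n-3)}+\frac{\lambda_n}{2(2n-3)}\right)\lambda_n
	=\left(1-\frac{16}{23n}+O(n^{-3/2})\right)\lambda_n.
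\end{equation*}
The error terms are summable, so $\lambda_n=O(n^{-16/23})$.
The relaxation time $2(n-3)/\lambda_n$ is thus at least $c\,n^{39/23}$.
\qed

\section{Concluding remarks}\label{sec:conclusions}

The table below collects the constants of the two arguments.
The last two columns give the exponents in the lower bounds for the relaxation time, without and with the correction.
\begin{equation*}
	\renewcommand{\arraystretch}{1.4}
	\begin{array}{lcccc}
		\hline
		\text{Model} & \text{Places for a new leaf} & \text{Correction } t & \text{Uncorrected} & \text{Corrected}\\
		\hline
		\text{Triangulations of an $n$-gon} & 4n-6 & (3\sqrt5-1)/22 & 3/2 & 1.75946\\
		\text{One-face maps of genus $g$} & 4n-6+12g & (3\sqrt5-1)/22 & 3/2 & 1.75946\\
		\text{Cladograms} & 2n-3 & 3/23 & 3/2 & 1.69565\\
		\hline
	\end{array}
\end{equation*}

We have not determined the true exponents, and we do not expect ours to be optimal.
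The correction \eqref{eq:F} looks at a single edge.
One could also use the increments of $f$ at nearby edges, at the price of replacing the pentagon in Lemma \ref{lem:bochner} by larger associahedra.
The main open question is whether the relaxation time of the triangulation walk is $n^{2+o(1)}$, which would match the upper bound of \cite{AFST26}, or whether its exponent lies strictly between $3/2$ and $2$.

Finally, our method does not cover the cubic planar maps of \cite{DNRR22}, whose number of faces tends to infinity.
The square and pentagon relations remain valid there.
What is missing is a counterpart of Lemma~\ref{lem:insertion}, because the number of ways to add a face depends on the map and not only on its size.

\end{document}
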